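\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\Res}{\mathcal R}
\newcommand{\Lin}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The optimal H\"older exponent for the signed PME]{A sign-changing focusing solution of the porous medium equation and the optimal H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal interior H\"older exponent for bounded weak solutions of $u_t=\Delta(|u|^{m-1}u)$, with no restriction on the sign, when $n\ge3$ and $m\ge m_0(n)$. It is exactly the anomalous exponent of a radial self-similar solution in which a negative core is swallowed by the surrounding positive phase. The estimate holds at the endpoint, in both space and time, and it implies a sharp Liouville theorem.
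\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions to the porous medium equation
\begin{equation}\label{pme}
\frac{\partial u}{\partial t}-\Delta(|u|^{m-1}u)=0,\qquad m>1,
\end{equation}
in $n$ space dimensions. Nonnegative solutions model the density of a gas, but here $u$ may change sign. The diffusivity $m|u|^{m-1}$ vanishes together with $u$, so solutions need not be smooth near their zeros. Accounts of the general theory are given in \cite{DK,V}.

Bounded weak solutions are locally H\"older continuous; see \cite{CF,DF}, and \cite{Li} for signed solutions. The proofs do not identify the best exponent. Finding it in dimensions $n\ge2$ is a long-standing problem \cite{GS,TU}, and it enters as an unknown parameter in the sharp estimates for the equation with a source \cite{AMU}. The main known obstruction is the focusing solution of Aronson and Graveleau \cite{AG}. This is a nonnegative self-similar solution that closes a spherical hole, and its pressure is not Lipschitz continuous. It governs radial hole filling \cite{AA1}, and its dependence on $m$ is studied in \cite{AGV,ABH}. There are also nonradial focusing solutions \cite{AA2}, so it is not clear in advance that the worst singularity is radial. The sharpest positive results require $m$ to be close to one, or hold only after a time lag; see \cite{CVW,GS,PS} and the references in \cite{GS}.

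We solve the problem for $n\ge3$ and all sufficiently large $m$. We construct a radial solution
\[
u_*(x,t)=(-t)^{\alpha\beta}f\big(|x|/(-t)^\beta\big),\qquad \beta=\frac1{2-(m-1)\alpha},
\]
whose profile $f$ is increasing, changes sign once, and grows like $r^\alpha$. The number $\alpha=\alpha(n,m)$ is a nonlinear eigenvalue of an ordinary differential equation. Our main result, Theorem~\ref{main}, says that \emph{every} bounded weak solution of \eqref{pme} satisfies
\[
|u(x,t)-u(x',t')|\le C\big(|x-x'|^\alpha+|t-t'|^{\alpha\beta}\big)
\]
locally. The solution $u_*$ shows that neither exponent can be increased. The plane and the remaining values of $m$ are not covered, and we do not compute the threshold $m_0(n)$. Similarity solutions describing the disappearance of a sign change were studied earlier by Hulshof, King and Bowen \cite{HKB}. We include a construction because we need estimates that are uniform in $m$. The new point is that $u_*$ is extremal among all solutions.

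The reason for the sign change is the following heuristic. For large $m$, a small region where $u\le0$ acts as a sink for the positive phase. The oscillation decays most slowly for the weakest sink that lasts until the final time. A region where $u\approx-1$ takes twice as much mass to fill as a hole does, so a smaller region lasts equally long.

The difficulty is that a general solution cannot be ordered with $u_*$. We compare the two through an integral functional whose first variation at $u_*$ solves the adjoint linearized equation. Its derivative is computed by completing a square along a family of stationary profiles, as in the Weierstrass theory of fields of extremals and in Zelenyak's Lyapunov functionals \cite{Z}. The exact profiles cross each other, so in one region we use constant multiples of them. Here we borrow an observation of Avelin and Lukkari \cite{AvL}: a multiple of a solution solves the equation up to an error proportional to its Laplacian. The resulting functional is monotone up to terms that can be controlled after integration in time.

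Section~\ref{sec:prel} collects the local estimates and the basic identity. The focusing solution is constructed in Section~\ref{sec:prof}, and the functional in Section~\ref{sec:fun}. Section~\ref{sec:err} deals with the error term, and Section~\ref{sec:main} contains the regularity and Liouville theorems.

\section{Weak solutions and self-similar variables}\label{sec:prel}

Throughout, $n\ge3$ and $m$ is large. Unless stated otherwise, positive constants $C,c$ do not depend on $m$, and $o(1)$ refers to $m\to\infty$. We write $f\asymp g$ if $c\le f/g\le C$, and $f_\pm=\max(\pm f,0)$. Put
\[
\mu=1-\frac1m,\qquad \kappa=\frac2\mu,\qquad b(s)=m|s|^{1/m}\sgn s,\qquad db=|s|^{-\mu}ds .
\]
The function $v(x,t)=(|u|^{m-1}u)(x,t/m)$ satisfies
\begin{equation}\label{eq}
\partial_tb(v)=\Delta v .
\end{equation}

\begin{definition}
A \emph{solution} of \eqref{eq} is a locally bounded function $v$ with $\nabla v\in L^2_{loc}$ which satisfies \eqref{eq} in the sense of distributions. The corresponding $u$ is a \emph{weak solution} of \eqref{pme}.
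\end{definition}

Solutions have an interior modulus of continuity depending only on $n$, $m$ and their supremum \cite{S,Li}, and they are smooth where $v\ne0$. We use existence and comparison for the Dirichlet problem in cylinders \cite[Chapters 5 and 6]{V}. If $v$ is a solution, so are $-v$ and $Av(rx,A^\mu r^2t)$ for $A,r>0$.

Let $|v|\le M_0$ in a cylinder $Q$, and let $Q'\subset Q$ stay away from its parabolic boundary. Testing the Steklov averaged equation with $\partial_tv_h$ times the square of a cutoff gives
\begin{equation}\label{vt}
\iint_{Q'\cap\{v\neq0\}}|v|^{-\mu}v_t^2\le C(M_0,Q,Q')\iint_Q|\nabla v|^2 ,
\end{equation}
and $v_t\in L^2_{loc}$. Hence Lipschitz functions of $(x,t,v)$ with compact support are admissible test functions. This gives the usual Caccioppoli estimates, and Kato's inequality
\begin{equation}\label{kato}
\partial_tb(v)_\pm\le\Delta v_\pm .
\end{equation}

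\begin{lemma}\label{thin}
Let $v$ be a solution.
\begin{enumerate}
\item There is $c_*(n)>0$ such that if $v\le A$ in $Q=B_r(x_0)\times(t_0-A^{-\mu}r^2,t_0]$ and $|\{v>A/10\}\cap Q|\le c_*|Q|$, then $v(x_0,t_0)\le A/5$.
\item If $v\le M_0$ in $B_r(x_0)\times(t_0-1,t_0]$ and $|\{v(\cdot,t)>k\}\cap B_r(x_0)|\le\varrho^n$ for all these $t$, where $k>0$, then
\[
v(x_0,t_0)\le C(k+\varrho^2+e^{-cr/\varrho}),
\]
with constants depending only on $n$ and $M_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w=(b(v)-b(A/10))_+$ is a subsolution of $w_t=\dv(\max(v,A/10)^\mu\nabla w)$. The coefficient lies between $A^\mu/10$ and $A^\mu$, and $w\asymp A^{-\mu}(v-A/10)_+$. Thus (1) is Moser's local maximum principle \cite{M}.

For (2), apply (1) repeatedly with $A_i=5^{-i}M_0$ and radius $C\varrho$. This is possible while $A_i\ge10k$. The first $i$ steps use up a distance $Ci\varrho$ and a time at most $C\varrho^2/A_i$.
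\end{proof}

For small $\sigma>0$ let
\[
\beta=\frac1{2-\mu\sigma},\qquad\gamma=\beta\sigma,\qquad\nu=n+\frac\sigma m .
\]
For $t<0$ we write $v(x,t)=|t|^\gamma V(y,\tau)$ with $y=x/|t|^\beta$ and $\tau=-\log|t|$. Then \eqref{eq} becomes
\[
\partial_\tau b(V)=\Res[V]:=\Delta V-\beta y\cdot\nabla b(V)+\frac\gamma m\,b(V).
\]
If $\Res[g]=0$, then $\Res[g^\lambda]=0$ for $g^\lambda(y)=\lambda^\kappa g(y/\lambda)$.

Fix such a $g\in C^1$, and let $\varphi(y,s)$ be locally Lipschitz and nondecreasing in $s$. Suppose that $\varphi_s=0$ outside a closed region $\Sigma$ which is swept out by \emph{leaves} $s=H(y,\lambda)$ with $\partial_\lambda H<0$. Suppose also that the graph of $g$ meets $\Sigma$ only along the leaf $\lambda=1$. Put $P(y,\lambda)=\varphi(y,H(y,\lambda))$ in $\Sigma$, and $P=\varphi$ outside. Spatial derivatives of $P$ and $H$ are taken at fixed $\lambda$.

We assume that $H$ is $C^1$, that $P$ is piecewise $C^1$, and that both have locally integrable second derivatives in $y$. We also assume that $\nabla P$ is continuous everywhere, and that $\partial\Sigma$ consists of leaves and of hypersurfaces on which $\partial_\lambda P=0$. Define
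\begin{equation}\label{K}
K(y,s)=\beta(\nu P+y\cdot\nabla P)+|s|^\mu\big(\Delta P+\varphi_s\Res[H]\big).
\end{equation}

\begin{lemma}\label{identity}
Suppose that $\varphi(y,V)$ has compact support in the domain of $V$, locally uniformly in $\tau$, and that $P$ decays rapidly along the leaves together with its derivatives. Then
\[
\frac d{d\tau}\int\!\!\int_g^V\varphi\,db\,dy=-\int\varphi_s|\nabla V-\nabla H|^2dy+\int\!\!\int_g^VK\,db\,dy .
\]
\end{lemma}

\begin{proof}
Let $\mathbf X=(\nabla P+\varphi_s\nabla H,\ \varphi_s|\nabla H|^2)$, a vector field in $(y,s)$-space, and let $T=\beta\dv_y\big(y\int_0^s\varphi\,db\big)+\frac\gamma mb(s)\varphi$. Test the equation with $\varphi(y,V)$, whose gradient is $\nabla P+\varphi_s(\nabla V-\nabla H)$. The derivative in question becomes
\[
-\int\varphi_s|\nabla V-\nabla H|^2dy+\int\big[\mathbf X(y,V)\cdot(-\nabla V,1)+T(y,V)\big]dy .
\]
The last integral vanishes for $V=g$. The normal component of $\mathbf X$ has no jumps, so by the divergence theorem this integral equals $\int\!\int_g^V(\dv\mathbf X+\partial_sT)\,ds\,dy$. In the coordinates $(y,\lambda)$ we have $\varphi_s=P_\lambda/H_\lambda$ and
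\[
\dv\mathbf X=\frac{\dv_y(H_\lambda\nabla P+P_\lambda\nabla H)-\partial_\lambda(\nabla P\cdot\nabla H)}{H_\lambda}=\Delta P+\varphi_s\Delta H .
\]
The mixed derivatives cancel, so this holds under our assumptions by mollification. Finally, $\partial_sT=\beta(\nu P+y\cdot\nabla P)b'(s)+\varphi_s(\Res[H]-\Delta H)$.
\end{proof}

\section{A sign-changing focusing solution}\label{sec:prof}

We now construct the profile and describe it for large $m$. From here on,
\[
R=\sqrt{(n-2)/m},\qquad\eps=R^{n-2},\qquad r=|y|,\qquad\xi=r/R,\qquad h(\xi)=1-\xi^{2-n}.
\]
Note that $mR^n=(n-2)\eps$. To a radial solution of $\Res[g]=0$ we attach the functions
\[
a=|g|^\mu,\qquad\theta=\frac{rg'}g,\qquad X=\frac{r^2}a,\qquad Y=\int_0^rs^{n-1}b(g(s))\,ds,\qquad F=r^{n-1}Eg',
\]
where $E>0$ solves $E'=-\beta rE/a$. The equation can be written in each of the forms
\begin{gather}
r^{n-1}g'=\beta r^nb(g)-\nu\beta Y,\qquad F'=-\frac\gamma mr^{n-1}Eb(g),\label{flux}\\
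a\Delta g=\beta rg'-\gamma g,\qquad r\theta'=\beta X(\theta-\sigma)-\theta(\theta+n-2).\label{theta}
\end{gather}

\begin{theorem}\label{profile}
For large $m$ there are $\sigma>0$ and a radial increasing $C^1$ solution of $\Res[g]=0$ with $g(R)=0$, such that $r^{-\sigma}g(r)$ has a positive finite limit as $r\to\infty$. Moreover
\[
\sigma/\eps\to\sigma_*:=\frac{n-2}{2^{n-2}\Gamma(n/2)},
\]
and the following hold with the normalization $E(R)=2$.
\begin{enumerate}
\item We have $cR^2/\log m\le a(0)=o(R^2)$. For $\xi<1$,
\[
|\theta|\le\frac n{1-\xi},\qquad|g|\ge R^2(\log m)^{-n}(1-\xi)^n .
\]
If $\xi<1$ and $X\ge(\log m)^n$, then $|\theta|\ge n$ and $\xi\ge1/2$. Further, $F\asymp\eps$ on $[\sqrt{a(0)},R]$, and $E\asymp a(0)^{-n/2}$ for bounded $r^2/a(0)$.
\item On bounded subsets of $\{\xi\ge1\}$ we have $g\to h$ and $F/\eps\to n-2$ uniformly, and $Rg'\asymp E\asymp1$. Locally in $\{\xi>1\}$ we have $g\to h$ and $E\to1$ with all $\xi$-derivatives.
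\item We have $g\to1$ and $E\to e^{-r^2/4}$ locally uniformly in $\{r>0\}$, and $\sigma\le\theta\le C(\xi^{2-n}+\eps)$ for $\xi\ge2$.
\end{enumerate}
\end{theorem}

\begin{proof}
We shoot with $\sigma/\eps\in[\sigma_*/2,2\sigma_*]$. All estimates are uniform in this range.

\emph{The core.} Start from $g(0)=-1$, $g'(0)=0$. By \eqref{flux}, $g$ increases while it is negative. Since $\gamma\to0$, we have $g\to-1$ locally uniformly, and $\vartheta=-\theta$ satisfies $\vartheta=o(1)$ on $(0,1]$ and $\vartheta(1)\ge c\gamma$. By \eqref{theta},
\[
r\vartheta'\ge r^2\vartheta/2+\vartheta(\vartheta-n+2).
\]
Hence $\vartheta$ first reaches $n$ at some $r_*\le C\sqrt{\log m}$, and $r_*\to\infty$. Up to this point $|g|\ge cr_*^{-n}$, so $X<(\log m)^n$. Beyond it, $r\vartheta'\ge2\vartheta^2/n$. Thus $g$ has a first zero $\hat R\le\sqrt e\,r_*$, and $\vartheta\le n/(1-r/\hat R)$. Integration gives $|g|\ge c\hat R^{-n}(1-r/\hat R)^n$.

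Now replace $g$ by $g^{R/\hat R}$. Then $g(R)=0$ and $a(0)=R^2/\hat R^2$, which proves (1) apart from its last sentence. In particular $b(g)/m\to-1$ locally uniformly in $\{\xi<1\}$. By \eqref{flux}, $g'(R)=(1+o(1))mR/2$, so $F(R)/\eps\to n-2$. The zero is simple. Therefore $1/a$ is integrable, and the solution continues uniquely and depends continuously on $\sigma$, as one sees by using $g$ as the independent variable.

In the core we have $E\le E(0)e^{-\beta r^2/(2a(0))}$, and $E\asymp E(0)$ for bounded $r^2/a(0)$. Hence \eqref{flux} gives $F\asymp\gamma E(0)a(0)^{n/2}$ on $[\sqrt{a(0)},R]$. This completes (1).

\emph{The positive phase.} Let $\xi\ge1$ be bounded. While $0\le g\le m$, \eqref{flux} gives $|g'|\le C/R$ and $F=F(R)+O(\gamma R^n)$. So $g\le C$, and $g'\ge c/R$ because $E\le2$. It follows that $b(g)/m\to1$ for $\xi>1$, and then \eqref{flux} gives $r^{n-1}g'/(mR^n)\to1$. Together with \eqref{theta} this proves (2).

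Fix $r_1$. On $[2R,r_1]$ we have $E\ge c$ and $|g'|\le C\eps r^{1-n}$ as long as $1/4\le g\le2$. Combining this with (2), we see that these bounds persist, and that $g\to1$ and $E\to e^{-r^2/4}$ locally uniformly in $\{r>0\}$. By \eqref{flux},
\begin{equation}\label{limit}
\frac\theta\sigma=r^{2-n}e^{r^2/4}\Big(\frac{(n-2)\eps}\sigma-\frac12\int_0^rs^{n-1}e^{-s^2/4}ds\Big)+o(1).
\end{equation}
The bracket vanishes at $r=\infty$ exactly when $\sigma=\sigma_*\eps$.

\emph{Shooting.} Fix $r_1\ge\sqrt{8n}$ so large that $\theta(r_1)>2\sigma$ for $\sigma=\sigma_*\eps/2$ and $\theta(r_1)<\sigma$ for $\sigma=2\sigma_*\eps$. For $r\ge r_1$, and while $\sigma\le\theta\le2\sigma$, we have $rX'\ge X$ and $\beta X\ge2n$. By \eqref{theta}, orbits cross both edges of this strip transversally and outwards. The parameters for which $\theta$ first leaves it upwards, respectively downwards, thus form disjoint nonempty open sets. So for some $\sigma$ the orbit stays in the strip for all $r\ge r_1$.

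For this $\sigma$, \eqref{limit} forces $\sigma/\eps\to\sigma_*$. The function $F$ decreases on $(R,\infty)$ and is positive for large $r$, so $g'>0$. A positive $\theta$ cannot cross the level $\sigma$ upwards, and (3) follows. Finally, $\beta X(\theta-\sigma)\le4n\sigma$ for $r\ge r_1$. Indeed, the opposite inequality would persist by \eqref{theta} and drive $\theta$ out of the strip. Hence $(\theta-\sigma)/r$ is integrable at infinity.
\end{proof}

We fix these $\sigma$ and $g$. The adjoint of the equation linearized at $g$ is given by the operator
\[
\Lin f=a\Delta f+\beta(\nu f+y\cdot\nabla f).
\]

\begin{lemma}\label{adjoint}
The function $\rho=E(\kappa g-rg')$ belongs to $C^1\cap W^{2,1}_{loc}$, and $\Lin\rho=0$. Moreover
\begin{equation}\label{rho}
\begin{split}
r\rho'&=(\kappa+n-2)r^{2-n}F-\frac{r^2Eb(g)}{m-1},\\
z:=\nu\rho+r\rho'&=\nu E\Big(\kappa g-\frac{r^{2-n}Y}{m-1}\Big).
\end{split}
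\end{equation}
On bounded subsets of $\{\xi\ge1\}$ we have $|z|\le C(g+R^2)$, and $\rho\to2-n\xi^{2-n}$ in $C^1$ as a function of $\xi$.
\end{lemma}

\begin{proof}
The first formula follows from \eqref{theta} and $\beta\kappa-\gamma=1/\mu$. The second follows from \eqref{flux} and $\kappa+n-2-\nu=1/((m-1)\beta)$. Differentiating $r^{n-1}\rho'$ gives $a\Delta\rho=-\beta z$. The last assertions follow from Theorem~\ref{profile}(2).
\end{proof}

\section{An almost monotone functional}\label{sec:fun}

In this section we build two weights $\varphi_1,\varphi_2$ with $\varphi_1+\varphi_2=\rho$ on the graph of $g$, and apply Lemma~\ref{identity} to them. The first weight measures the positive phase, and the second the negative core.

Four parameters appear, and they are fixed in this order: $M\ge8$ large, $\delta_0$ small, $L$ large, and $\delta$ small. All of them depend only on $n$, and $m$ is chosen last. We put
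\[
\lambda_0=(2M)^{-1/2},\qquad\eta=m^{-1/4},
\]
so that $\eps=o(\eta)$, and we take $\delta<\lambda_0$. Constants may depend on $M,\delta_0,L$. Dependence on $\delta$ is shown by writing $C_\delta$, and is also allowed in terms $o(1)$.

\subsection*{Splitting the adjoint solution}
Let $g(R_1)=2R^2$, so that $R_1/R=1+O(R^2)$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $r\ge R$, define the radial function $\tilde\rho$ by
\[
\Delta\tilde\rho=\chi(g/R^2)\Delta\rho,\qquad\tilde\rho=\rho\quad\text{for }r\ge R_1 .
\]
By Lemma~\ref{adjoint}, $|\Delta\tilde\rho|\le C$ for bounded $\xi$, and $\nu\tilde\rho+r\tilde\rho'=O(R^2)$ on $[R,R_1]$. Next consider the harmonic functions
\[
Q(\xi,\lambda)=q\int_\lambda^{\lambda_1}s\,h(\xi/s)\,ds=q\,\frac{\lambda_1^2-\lambda^2}2-q\,\frac{\lambda_1^n-\lambda^n}n\,\xi^{2-n}.
\]
Choose $q>0$ and $\lambda_1>1$ so that $Q(\xi,1)$ has the Cauchy data of $\tilde\rho$ at $\xi=1$. In the limit this means $q(\lambda_1^2-1)/2=2$ and $q(\lambda_1^n-1)/n=n$. The quotient of the two left hand sides increases from $1$ to $\infty$ with $\lambda_1$. So the choice is possible, $q\asymp1$, and $\lambda_1\to\lambda_*(n)>1$. The remainder $e=\tilde\rho-Q(\xi,1)$ satisfies
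\begin{equation}\label{e}
|\Delta e|\le C,\qquad|e|+|re'|\le CR^2h(\xi)\qquad\text{for bounded }\xi\ge1 .
\end{equation}

Let $N_\delta$ be the mollification of $\xi^{2-n}$ by a standard radial kernel supported in $B_\delta$. Put
\[
\ell(\xi)=q\Big(\frac{\lambda_1^2}2-\frac{\lambda_1^n}nN_\delta(\xi)-\frac{n-2}{2n}\xi^2\Big)\quad\text{for }\xi\le\lambda_1,\qquad\ell=0\quad\text{for }\xi\ge\lambda_1,
\]
and $j=\nu\ell+\xi\ell'$. Derivatives of $\ell$ are taken in $\xi$. The function $\ell$ is $C^{1,1}$, and it touches $Q(\cdot,\lambda)$ to first order at $\xi=\lambda$ for $\delta\le\lambda\le\lambda_1$. We have $\Delta\ell=-q(n-2)$ on $(\delta,\lambda_1)$, and $-C\le\Delta\ell\le C\delta^{-n}$ on $[0,\delta]$.

On $[\delta,\lambda_1]$ the function $j$ is uniformly concave, with $j(\lambda_1)=0$ and $j(1)=O(R^2)$. Hence there are $1<\xi_0<\xi_1<\lambda_*$, depending only on $n$, such that
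\begin{equation}\label{j}
\begin{gathered}
j(1)=O(R^2),\qquad j'\ge c\ \text{ on }[\delta,\xi_1],\qquad j\ge-CR^2\ \text{ on }[1,\infty),\\
j'\ge0\ \text{ and }\ j\le-c\,\delta^{2-n}\ \text{ on }[0,\delta].
\end{gathered}
\end{equation}
The last line holds because $N_\delta$ is decreasing and superharmonic. We set $\tilde\rho=\ell(\xi)$ for $r\le R$, and
\[
\omega=\tilde\rho-\rho,\qquad J=\Lin\tilde\rho=\Lin\omega .
\]
Both $\omega$ and $J$ vanish for $r\ge R_1$.

\begin{lemma}\label{omega}
The function $\omega$ is $C^1$ and nonincreasing, and
\[
\omega\le CR^2+\eps^{-1}(\log m)^n(1-\xi)_+,\qquad J\le CR^2-c(1-\xi)_+ .
\]
For $r\ge R$ we have $|J|\le CR^2$ and $|J'|\le Cg'$.
\end{lemma}

\begin{proof}
On $(R,R_1)$ we have $z>0$ by \eqref{rho}, so $\Delta\omega=(1-\chi)\beta z/a\ge0$. In the core $-Y\ge cmr^n$, so $z\ge cr^2E$ for $r\ge C_0\sqrt{a(0)}$ with a suitable $C_0$. By \eqref{flux},
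\[
ag'\le\beta ra\Big(\frac\nu n|b(g(0))|-|b(g)|\Big)\le Cr\,a(0).
\]
Hence on $[C_0\sqrt{a(0)},R)$ we have $z/a\ge cr^{3-n}F/(ag')\ge c/a(0)$. Since $\Delta\tilde\rho\ge-CR^{-2}$ and $a(0)=o(R^2)$, we get $\Delta\omega\ge0$ here as well. As $\omega'(R_1)=0$, it follows that $\omega'\le0$ for $r\ge C_0\sqrt{a(0)}$. For smaller $r$, \eqref{rho} gives $\rho'\ge c\,a(0)^{-n/2}r$, while $\tilde\rho'\le C_\delta R^{-2}r$.

By \eqref{rho}, $R|\omega'|\le C$ on $[R,R_1]$, and $R|\omega'|\le C_\delta+CR^2E(0)\le\eps^{-1}(\log m)^n$ in the core. This gives the bound for $\omega$. In the core $J=\beta j+R^{-2}a\Delta\ell$, so the bound for $J$ follows from \eqref{j}. On $[R,R_1]$ we have $J=\beta(\nu\tilde\rho+r\tilde\rho'-\chi z)$. The last two claims follow from $|\Delta\tilde\rho|\le C$, $|z|\le CR^2$ and $Rg'\asymp1$.
\end{proof}

\subsection*{The first weight}
For a given $\lambda$ we write $\bar r=r/\lambda$ and $\zeta=\xi/\lambda$. For $\lambda_0\le\lambda\le\lambda_1$ and $\xi\ge\lambda$, let
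\begin{align*}
H_{in}&=\lambda^{-\kappa}g(\bar r),&P_{in}&=Q(\xi,\lambda)+A_0(\lambda)\big[e(\bar r)+2\delta_0(\lambda-1)h(\zeta)^2\big],\\
H_{out}&=\lambda^{-\kappa}g(\lambda r),&P_{out}&=A(\lambda)\rho(\lambda r),
\end{align*}
where $A_0=(\lambda_1^2-\lambda^2)/(\lambda_1^2-1)$ and $A=A_0\,(1+\delta_0(\lambda-1))$. With $\chi=\chi(\xi/L)$, put
\[
H=(1-\chi)H_{in}+\chi H_{out},\qquad P=(1-\chi)P_{in}+\chi P_{out}.
\]
Then $H(\cdot,1)=g$, $P(\cdot,1)=\tilde\rho$ and $P(\cdot,\lambda_1)=0$.

For $\xi\le2L$ we have $\partial_\lambda H_{in}\asymp-1$, and by \eqref{e}
\[
\partial_\lambda P_{in}=-h(\zeta)\big(q\lambda+O(\delta_0)+o(1)\big).
\]
We fix $\delta_0$ so that $\partial_\lambda P_{in}\asymp-h(\zeta)$ and $A'\le-c$. Next, $\rho=Eg(\kappa-\theta)$, and $r\rho'\le CEg\theta$ in the positive phase by \eqref{rho}. So Theorem~\ref{profile}(3) gives, for $\xi\ge L$ and $L$ large,
\[
\partial_\lambda H_{out}\asymp-g(\lambda r),\qquad\partial_\lambda P_{out}\le-c\,\rho(\lambda r)<0 .
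\]
The constants in these monotonicity estimates do not depend on $L$.

Let $\Sigma_1$ be the region swept out by the leaves $H$. Define $\varphi_1=P$ on $\Sigma_1$, $\varphi_1=P(y,\lambda_0)$ above $\Sigma_1$, and $\varphi_1=\ell(\xi)$ both below $\Sigma_1$ and for $\xi\le\lambda_0$. This weight satisfies the structural assumptions of Section~\ref{sec:prel}, and $\varphi_1(y,g)=\tilde\rho$. Let $K_1$ be the associated function \eqref{K}. Where $\varphi_1=\ell$, we have
\begin{equation}\label{Kl}
K_1=\beta j(\xi)+R^{-2}|s|^\mu\Delta\ell(\xi).
\end{equation}

\begin{lemma}\label{K1}
\begin{enumerate}
\item On $\Sigma_1\cap\{\xi\le L\}$,
\[
K_1=J(\bar r)+\beta\big(j(\lambda)-j(1)\big)+(\lambda-1)a(\bar r)\Big[\frac{4\delta_0A_0h'(\zeta)^2}{\lambda^4R^2}+O(1)\Big].
\]
\item Above $\Sigma_1$ we have $K_1\le-c$ for $\lambda_0\le\xi\le L$.
\item On $\Sigma_1\cap\{L\le\xi\le2L\}$ we have $|K_1|\le(CL^{2-n}+o(1))r^{-2}|\lambda-1|$, with $C$ independent of $L$. On $\Sigma_1\cap\{\xi\ge2L\}$ we have $K_1=0$.
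\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\lambda=1$ we have $K_1=J$, and we compare with this value at fixed $\zeta$. Note that $h(\zeta)\le Ca(\bar r)$ and $|s|^\mu=\lambda^{-2}a(\bar r)$. The leaf $H_{in}$ is a constant multiple of the exact profile $g^\lambda$. As in \cite{AvL},
\[
\Res[H_{in}]=(\lambda^{-\kappa-2}-\lambda^{-\kappa/m})(\Delta g)(\bar r).
\]
Since $a\Delta g$ is bounded and $\varphi_s=O(h)$, this term contributes $O(|\lambda-1|a)$. By \eqref{e}, so does the change in the terms containing $e$.

The rest of $P_{in}$ is a smooth function of $(\zeta,\lambda)$. Applying $\nu+\zeta\partial_\zeta$ to it gives $j(\lambda)$ plus $h(\zeta)$ times a smooth function. Its Laplacian is $4\delta_0A_0(\lambda-1)h'(\zeta)^2/(\lambda R)^2$. This proves (1).

(2) The same computation gives $\nu P+y\cdot\nabla P\le j(\lambda_0)+Ch$ and $\Delta P\le-cR^{-2}$, while $s^\mu\ge ch$.

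(3) The leaf $H_{out}$ is the exact profile $g^{1/\lambda}$, and $\Lin\rho=0$. So $K_1=0$ for $\xi\ge2L$. On $L\le\xi\le2L$, the functions $P$ and $H$ converge smoothly in $(\xi,\lambda)$. The limits are $2A(\lambda)+O(\xi^{2-n})$ and $\lambda^{-2}+O(\xi^{2-n})$, with the corresponding bounds for derivatives. Hence $|\partial_\lambda(R^2K_1)|\le CL^{-n}+o(1)$, and $K_1=0$ for $\lambda=1$.
\end{proof}

For the rest of this section and in the next one, $v$ is a solution in $B_{101}\times(-2,0]$ with
\begin{equation}\label{small}
|v|\le\delta^2\le\lambda_*^{-2}/4,
\end{equation}
extended by zero in space. Since $\theta\ge\sigma$, the graph of $V$ lies below $\Sigma_1$ for $|x|\ge1$ and $\tau\ge0$. So Lemma~\ref{identity} applies to
\[
\F_1=\F_1[V]=\int\!\!\int_g^V\varphi_1\,db\,dy .
\]
Let $\D\ge0$ be the integral of the square in that lemma. We shall work at times when
\begin{equation}\label{A}
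|V|\le M\quad\text{in }B_1,\qquad|V|\le H(y,\lambda_0)\quad\text{outside }B_1 .
\end{equation}
Then $|V|\le3M$ in $B_{20}$, and $V\le H(y,\lambda_0)$ for $\xi\ge L$.

For $\xi\ge\xi_1$ define $\Lambda(y)$ by $V=H(y,\Lambda)$, with $\Lambda=\lambda_0$ above $\Sigma_1$ and $\Lambda=\min(\xi,\lambda_1)$ below it. The integrand of $\D$ is then $P_\lambda H_\lambda|\nabla\Lambda|^2$. Put
\[
k=\min(\Lambda,\xi_0)-1,\qquad\mathcal A=\{\xi_1R<r<20\},\qquad Z=\{y\in\mathcal A:\Lambda\ge\xi_0\},
\]
and let $\bar k$ be the mean of $k$ over the unit sphere. We have $|k|\asymp|\Lambda-1|$ and $\int_{\mathcal A}|\nabla k|^2\le C\D$. Extend $k$ to the inner ball with comparable Dirichlet integral. The inequalities of Hardy, Sobolev and Poincar\'e give
\begin{equation}\label{hardy}
\int_{\mathcal A}r^{-2}(k-\bar k)^2+\|k-\bar k\|_{L^{2n/(n-2)}(\mathcal A)}^2\le C\D,
\end{equation}
with $C$ independent of $L$. Finally, let $\F_{out}$ be the part of $\F_1$ coming from $\{\xi>2L\}$. Under \eqref{A},
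\begin{equation}\label{out}
|\F_1-\F_{out}|\le C_\delta\int_{\xi<2L}|b(V)-b(g)|\le C_\delta\eps .
\end{equation}

\begin{lemma}\label{coarse}
At almost every time when \eqref{A} holds,
\[
\F_1'\le-\D+C_\delta\eps,\qquad|\bar k|\le C\big(|\F_{out}|+\sqrt\D\big).
\]
If also $|\F_1|\le\eta$, then $\int_Zr^{-2}\le C\D$ and $|Z|\le C\D^{n/(n-2)}$.
\end{lemma}

\begin{proof}
Between the graphs of $g$ and $V$ we have $K_1=0$ for $\xi\ge2L$, and $|K_1|\le C_\delta(1+R^{-2}|s|^\mu)$ otherwise. This gives the first inequality.

Write $\F_{out}=\int_{\xi>2L}\Phi(r,\Lambda)\,dy$ with $\Phi(r,\lambda)=\int_1^\lambda P\,\partial_\lambda b(H)\,d\lambda$. Let $w=\rho g$. Then
\[
|\partial_\lambda\Phi|\le Cw(\lambda r),\qquad\D\ge c\int_{\xi>2L}w(\Lambda r)|\nabla\Lambda|^2,\qquad\Big|\int_{\xi>2L}\Phi(r,\lambda)\,dy\Big|\ge c|\lambda-1| .
\]
Let $\bar\Lambda$ be the mean of $\Lambda$ over the unit sphere. We claim that replacing $\Lambda$ by $\bar\Lambda$ changes $\F_{out}$ by at most $C\sqrt\D$. For $r<1$ this is the Poincar\'e inequality.

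For $r>1$, let $T(r,\lambda)=\int_r^\infty\Phi(s,\lambda)s^{n-1}ds$. By Theorem~\ref{profile}(3) we have $w\asymp Eg^2$, and $(\log(r^{n-1}Eg^2))'\le-1$ for $r\ge C$. Hence $|\partial_\lambda T|\le Cr^{n-1}w(\lambda r)$. On each ray,
\[
\int_1^\infty\Phi(r,\Lambda)r^{n-1}dr=T(1,\Lambda|_{r=1})+\int_1^\infty\partial_\lambda T(r,\Lambda)\,\partial_r\Lambda\,dr .
\]
The trace and Cauchy--Schwarz inequalities now prove the claim. Since $|\bar k|\le|\bar\Lambda-1|+C\sqrt\D$, the second inequality follows.

The estimates for $Z$ are trivial if $\D\ge c$. Otherwise $|\bar k|\le(\xi_0-1)/2$ by \eqref{out}, and they follow from \eqref{hardy}.
\end{proof}

\subsection*{The second weight}
Let $r_0=1/\log m$, $\psi(r)=1-\chi(2r/r_0)$ and $B(\lambda)=\min(2,(2\lambda-1)_+)$. The exact profiles satisfy $\partial_\lambda g^\lambda<0$ for $\bar r\le R_1$. Let $\Sigma_2$ be the region they sweep out for $\lambda\ge1/2$, $\bar r\le R_1$ and $r\le r_0$. Define
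\[
\varphi_2(y,g^\lambda(y))=-\psi(r)B(\lambda)\omega(\bar r)\quad\text{on }\Sigma_2,\qquad\varphi_2=0\quad\text{elsewhere}.
\]
By Lemma~\ref{omega}, $\varphi_2$ is nondecreasing in $s$. On $\Sigma_2$ we have $s\le2R^2(r/R_1)^\kappa\le Cr^2=o(1)$. Since $g/r^\kappa$ increases on $[R,(1+c)R]$ and $g\ge c$ further out, the graph of $g$ lies above $\Sigma_2$ for $r>R_1$. Thus Lemma~\ref{identity} applies to $\F_2=\int\!\int_g^V\varphi_2\,db\,dy$, with
\begin{equation}\label{K2}
-K_2=B(\lambda)\Big[\psi J(\bar r)+\beta r\psi'\omega(\bar r)+|s|^\mu\Big(\frac{2\psi'}r\,\bar r\omega'(\bar r)+\omega(\bar r)\Delta\psi\Big)\Big].
\end{equation}
At negative levels $s$, the symbols $\lambda$ and $\zeta$ always refer to $s=g^\lambda(y)$. We set $(1-\zeta)_+=0$ for $s\ge0$. By Theorem~\ref{profile}(1), at fixed $y$ and for bounded $s$,
\begin{equation}\label{db}
(1-\zeta)_+|db|\le C\,|d\lambda|/\lambda .
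\end{equation}

\begin{lemma}\label{F2}
We have $\F_2\ge-m^{-1/2}$. If \eqref{A} holds and $|Z|\le C_\delta R^n$, then $\F_2\le m^{-1/2}$.
\end{lemma}

\begin{proof}
Write $\F_2=I[V]-I[g]$, where $I[V]=\int\!\int_V^\infty|\varphi_2|\,db\,dy\ge0$. The inner integral vanishes outside $Z\cup B_{\xi_1R}$. For $s\ge-M$, Theorem~\ref{profile}(1) gives $\lambda\le m$ on $\Sigma_2$. So the inner integral is at most $C\eps^{-1}(\log m)^{n+1}$, by Lemma~\ref{omega} and \eqref{db}. Hence $I[g]$, and $I[V]$ under the stated assumptions, are at most $C_\delta R^2(\log m)^{n+1}$.
\end{proof}

For $\xi\le\xi_1$ let $d(y,s)=\min(|\lambda-1|,1/4)$. For $s>0$ we use the parameter of $\Sigma_1$ here, and put $d=1/4$ outside $\Sigma_1$. Writing $[g,V]$ for the unoriented interval between $g(y)$ and $V(y)$, define
\[
\G=\int_{\xi<\xi_1}\int_{[g,V]}d(y,s)\,db\,dy+\int_{\xi>\xi_1}\psi\int_{[g,V]}(1-\zeta)_+\,db\,dy .
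\]
The main estimate concerns $\F=\F_1+\F_2$.

\begin{theorem}\label{fine}
There are $c_1>0$ and numbers $\varpi_m\to\infty$ with the following property. At almost every time when \eqref{A} holds, $V\ge-m^{-1/(5n)}$ in $B_1$, $|\F_1|\le\eta$ and $|\F_2|\le2\eta$, we have
\[
\F'\le\F^2-c_1(\D+\G)+\B,
\]
where
\[
\B=\frac C{\delta^nR^2}\int_{B_{\delta R}}(V-c\,\delta^2)_++\frac C{R^2}\int_{B_{\xi_1R}}(V_--\varpi_mR^2)_+ .
\]
\end{theorem}

\begin{proof}
Let $K=K_1+K_2$. By Lemma~\ref{identity}, $\F'\le-\D+\int S\,dy$ with $S=\int_g^VK\,db$.

\emph{Step 1: the region $\xi\le\xi_1$.} Let $\lambda_m=(R^2/a(0))^{1/4}\to\infty$. We claim that
\begin{equation}\label{sign}
\sgn(s-g)\,K\le-c\,d,
\end{equation}
unless $s>0$ and $\xi\le\delta$, or $s<0$ and $\lambda>\lambda_m$.

For $s<0$, \eqref{Kl} and \eqref{K2} give
\[
K=\beta\big[j(\xi)-j(\zeta)+(1-B)j(\zeta)\big]+\frac{a(\bar r)}{R^2}\big[\lambda^2\Delta\ell(\xi)-B\Delta\ell(\zeta)\big],\qquad\zeta<1 .
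\]
By \eqref{j}, the first bracket times $\sgn(\lambda-1)$ is at least $c\,d$. This comes from $j(\xi)-j(\zeta)$ if $\zeta\ge1/2$, and from $(1-B)j(\zeta)$ if $\zeta\le1/2$. The second term is $o(1)d$ for $\lambda\le\lambda_m$, because $\Delta\ell$ is Lipschitz on $[0,\xi_1]$. This proves \eqref{sign} for $s<0$.

For $s>0$ outside $\Sigma_1$ we have $K_2=0$, and we use \eqref{Kl} and Lemma~\ref{K1}(2). On $\Sigma_1$ the bracket in Lemma~\ref{K1}(1) is positive, since $\lambda\le\xi_1$. So it suffices to show that $J(r/\lambda)+K_2=O(R^2|\lambda-1|)$. Both terms vanish unless $s\le CR^2$. In that case write $s=g^{\lambda'}(y)$ with $r/\lambda'$ close to $R$, so that $K_2=-B(\lambda')J(r/\lambda')$. Then
\[
c|\lambda-\lambda'|\le|g(r/\lambda)-g(r/\lambda')|=s|\lambda^\kappa-\lambda'^{-\kappa}|\le CR^2(|\lambda-1|+|\lambda'-1|).
\]
Thus $|\lambda'-1|\le2|\lambda-1|$, and the last part of Lemma~\ref{omega} finishes the proof of \eqref{sign}.

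Now suppose that $\xi\le\delta$ and $V>0$. The levels between $g^{1/2}(y)$ and $0$ have $db$-measure at least $m/2$, and there $K\le-c\,\delta^{2-n}$. For $s>0$ we have $K\le-c+C\delta^{-n}R^{-2}s^\mu$. The extra contribution to $S$ is therefore at most $C\delta^{-n}R^{-2}(V-c\,\delta^2)_+$.

Suppose instead that $V<g^{\lambda_m}(y)$. For $\lambda>\lambda_m$ we have $K\ge c-CR^{-2}|s|^\mu$, which adds at most $CR^{-2}V_-$ to $S$. The levels with $2\xi_1\le\lambda\le\lambda_m$ contribute at most $-c\log\lambda_m$, since $|db|\ge c\,|d\lambda|/\lambda$ there. With $\varpi_m=c\log\lambda_m$ we conclude that
\[
\int_{\xi<\xi_1}S\le-c\int_{\xi<\xi_1}\int_{[g,V]}d\,db\,dy+\B .
\]

\emph{Step 2: the region $\xi>\xi_1$.} Consider $K_1$ first, and let $\xi\le L$. By Lemma~\ref{K1}(1) and \eqref{j}, on $\Sigma_1$ we have
\[
\sgn(s-g)K_1\le C|\lambda-1|(a(\bar r)+R^2).
\]
Here $a(\bar r)|db|\le C|d\lambda|$, and $a(\bar r)\ge c$ for $\lambda\le\xi_0$, while the total $db$-measure is at most $Cm$. So these levels contribute at most $Ck^2$. Levels above $\Sigma_1$ contribute a negative amount. Levels below $\Sigma_1$ contribute at most $C+CR^{-2}V_-=o(R^{-2})$ by \eqref{Kl}, and they occur only on $Z$. Using Lemma~\ref{K1}(3) and \eqref{hardy}, we get
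\[
\int_{\xi>\xi_1}\int_g^VK_1\,db\,dy\le(CL^{2-n}+o(1))\int_{\xi_1<\xi<2L}r^{-2}k^2\le\frac14\D+C\eps\bar k^2 ,
\]
once $L$ is fixed large enough.

The term $K_2$ contributes only on $Z\cap B_{r_0}$, and only at levels $s<g$. By Lemma~\ref{omega}, the first term in \eqref{K2} gives at most $C-c\,\psi\int_{[g,V]}(1-\zeta)_+db$. The second term is nonpositive.

The third term is supported in $r_0/2\le r\le r_0$. If $s<0$ there, then $X(\bar r)=r^2/|s|^\mu\ge(\log m)^n$ by the lower bound on $V$. Hence, for either sign of $s$, we have $\bar r\asymp R$ and $|g|\le\bar rg'$ at $\bar r$. By \eqref{rho} it follows that
\[
\omega+\bar r|\omega'|\le C(1+R^2E),\qquad|ds|\le C(r_0/R)^2g'\,|d\bar r|,\qquad Eg'\le C/R .
\]
Since also $|s|\le Cr_0^2$, the third term contributes at most $Cr_0^{-2}\int(1+R^2E)|ds|\le C$. By Lemma~\ref{coarse}, $|Z\cap B_{r_0}|\le Cr_0^2\D=o(1)\D$. Altogether,
\begin{equation}\label{almost}
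\F'\le-\tfrac12\D-c\,\G+C\eps\bar k^2+\B .
\end{equation}

\emph{Step 3: the mean value.} Let $0<t<1/4$. In $\{\xi<\xi_1\}$, the set $\{d<t\}$ has $db\,dy$-measure at most $Ct\eps$, because $b(g)$ has total variation $O(m)$ on bounded $\xi$-intervals. Thus $\int_{\xi<\xi_1}|b(V)-b(g)|\le Ct\eps+\G/t$. This integral is also at most $C\eps$, so it is at most $C\sqrt{\eps\G}$. For $\xi_1<\xi<2L$ we have $|b(V)-b(g)|\le Cm|k|$. By \eqref{out} and \eqref{hardy},
\[
|\F_1-\F_{out}|\le C_\delta\big(\sqrt{\eps\G}+\sqrt{\eps\D}+\eps|\bar k|\big).
\]
The same splitting, with \eqref{db}, gives $\int\psi\int_{[g,V]}(1-\zeta)_+db\,dy\le C(\sqrt{R^n\G}+\G)$. By Lemma~\ref{omega} and $|Z|\le C\sqrt\D$,
\[
|\F_2|\le C\big(\sqrt{\eps\G}+\sqrt\D\big)+C\eps^{-1}(\log m)^n\big(\sqrt{R^n\G}+\G\big).
\]
We combine this with $|\F_2|\le2\eta$ to treat the term linear in $\G$, and obtain
\[
\eps\F_2^2\le C\eps(\D+\G)+C\big(R^2(\log m)^{2n}+\eta(\log m)^n\big)\G=o(1)(\D+\G).
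\]
Lemma~\ref{coarse} now yields $\eps\bar k^2\le C\eps\F^2+o(1)(\D+\G)$, and \eqref{almost} completes the proof.
\end{proof}

\section{The error term}\label{sec:err}

Our next task is to verify the hypotheses of Theorem~\ref{fine} and to absorb $\B$ after integration in time. For $\tau_0\ge0$ we use the rescaled solution
\[
v_0(x,t)=e^{\gamma\tau_0}v(e^{-\beta\tau_0}x,e^{-\tau_0}t),
\]
for which the time $t$ corresponds to $\tau=\tau_0-\log|t|$.

\begin{lemma}\label{apriori}
The constant $M$ can be chosen, depending only on $n$, so that the following holds. If $\F_1[V]\le\eta$ and $\F_1[-V]\le\eta$ on $[0,\tau_0]$, then \eqref{A} holds on $[0,\tau_0]$, and $|v_0|\le C$ in $B_{20}\times[-1,0]$.
\end{lemma}

\begin{proof}
As long as $|V|\le M$ in $B_1$, the second part of \eqref{A} follows by comparison with the exact solutions $\pm g^{1/\lambda_0}$ in $\{|y|>1,\ |x|<100\}$. The inequality on the lateral boundary is strict, so comparison in finitely many cylinders suffices.

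The first part holds for $\tau\le1$ by \eqref{small}, and we show that it improves itself. The set where $V\le g$ contributes at least $-C(n)$ to $\F_{out}$, because $\varphi_1=0$ below $\Sigma_1$ for $\xi>2L$. Where $V\ge g$, the integrand is at least $\rho\,(b(V)-b(g))$. By \eqref{out},
\[
|\{|V|>M/3\}\cap B_2|\le C(n)/\log(M/6).
\]
For large $M$, Lemma~\ref{thin}(1) with $A=4M$ and $r=1$ gives $|V|\le4M/5$ in $B_1$. By continuity, \eqref{A} persists up to $\tau_0$.

The last claim follows by comparing $\pm v_0$ with the supersolution $e^{t+1}(4M+|x|^2/(6n))$ in the ball of radius $100e^{\beta\tau_0}$.
\end{proof}

In the remaining lemmas of this section we assume that the hypothesis of Lemma~\ref{apriori} holds on $[0,\tau_0+1]$, that $\tau_0\ge2$, and that $|\F_1[V]|\le\eta$ on $I=[\tau_0-2,\tau_0+1]$. By Lemma~\ref{coarse},
\[
D:=\int_I\D\,d\tau\le3\eta .
\]
Fix $p$ with $\lambda_*^{-2}<p<\xi_0^{-2}$. For large $L$, the same lemma gives
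\begin{equation}\label{low}
|\{v_0(\cdot,t)<p\}\cap B_{10}|\le C\big(R^n+\min(\D,\D^{n/(n-2)})\big)
\end{equation}
for almost every $t\in[-e^2,-1/e]$. We also fix such a time $t_*\in[-e^2,-e]$ at which $\D\le D$.

\begin{lemma}\label{negative}
We have $v_0\ge-C(R^2+D^{2/(n-2)})$ in $B_2\times[-1,-1/e]$, and $v_0\ge-m^{-1/(4n)}$ in $B_2\times[-1,0]$.
\end{lemma}

\begin{proof}
Let $N(t)=|\{v_0(\cdot,t)<0\}\cap B_{10}|$. Where $v_0<-R^2$ we have $|b(v_0)|\ge m/2$. So \eqref{kato} gives, for $t\ge t_*$,
\[
|\{v_0(\cdot,t)<-R^2\}\cap B_3|\le CN(t_*)+\frac Cm\int_{t_*}^tN .
\]
By \eqref{low} and Young's inequality, this is at most $C(R^n+D^{n/(n-2)})$ for $t\le-1/e$. It is at most $C(D^{n/(n-2)}+1/m)$ for all $t\le0$. Now apply Lemma~\ref{thin}(2) to $-v_0$.
\end{proof}

The value $v(0,0)$ enters only through the next lemma. It is an estimate in the spirit of Aronson and Caffarelli \cite{AC}, but it is uniform in $m$ and allows sign changes. We obtain it from a lower barrier that is monotone in time after rescaling, as in \cite{BC}.

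\begin{lemma}\label{harnack}
Fix $C_2$. If $D\le C_2\eps$ and $v_0(0,0)\le\delta^2$, then for large $m$
\[
\int_{-1}^{-1/e}\fint_{B_{\delta R}}(v_0)_+\,dx\,dt\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{energy}
\int_{-2}^{-1/e}\int_{B_2}|\nabla v_0|^2\le C\eps .
\end{equation}
In $B_{4LR}$ this is the Caccioppoli estimate for $v_0$. On $\{v_0<p\}$ it is the Caccioppoli estimate for $(p-v_0)_+$, started at $t_*$. Indeed, by \eqref{low} the initial term is at most $CmR^n$ and the cutoff term is at most $C(R^n+D)$. On the remaining set $V=H(y,\Lambda)$, so $|\nabla V|\le C(|\nabla\Lambda|+\eps r^{1-n})$. This proves \eqref{energy}.

Let $f=\mathbf 1_{\{v_0>\delta^2\}}|\Delta v_0|+4|\nabla v_0|$. By \eqref{energy} and \eqref{vt}, all $t_1\in[-1,-1/e]$ outside a set of measure $o(1)$ satisfy
\[
\|f(\cdot,t_1)\|_{L^2(B_1)}^2+\D\le\eps\log m .
\]
Since $v_0$ is bounded, it suffices to prove the estimate at such a time $t_1$.

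Let $\mathbf G$ be the Green operator of $-\Delta$ in $B_1$. We have $\|\max(|x|,\delta R)^{2-n}\|_{L^2(B_1)}^2\le C_\delta R^{3-n}$, and therefore $\fint_{B_{\delta R}}\mathbf Gf\le C_\delta\sqrt{R\log m}=o(1)$. Put
\[
w_1=\big((1-|x|^2)(v_0(\cdot,t_1)-\delta^2)_+-\mathbf Gf\big)_+ .
\]
Kato's inequality gives $\Delta w_1\ge-C_1$ for a constant $C_1$. The set $Z'=\{w_1<\delta^2\}$ lies in the shell $\{1-|x|\le C\delta^2\}$, apart from the sets $\{v_0<p\}$ and $\{\mathbf Gf>\delta^2\}$, which have measure $o(1)$. Hence $\mathbf G\mathbf 1_{Z'}\le C\delta^4+o(1)$. Define
\[
w_0=w_1-3C_1\mathbf G\mathbf 1_{Z'}-e^{2C_1}m^{-1/(4n)} .
\]
For small $\delta$ we have $w_0\ge w_1-\delta^2/2$. Considering $Z'$ and its complement separately, we find
\[
\Delta w_0+\frac{2C_1}m\,b(w_0)\ge0\quad\text{in }B_1 .
\]

Let $w$ solve $\partial_sb(w)=\Delta w+\frac{2C_1}mb(w)$ in $B_1$, with initial and boundary values $w_0$. Under the change of time $t=t_1+\int_0^se^{2\mu C_1s'}ds'$, the function $e^{-2C_1s}w$ solves \eqref{eq}, so comparison is available. Since $w_0$ is a stationary subsolution, $w$ is nondecreasing in $s$. The time $t=0$ corresponds to some $s_0\in[c,1]$. By Lemma~\ref{negative} and comparison, $e^{-2C_1s}w\le v_0$ for $s\le s_0$.

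The function $W=\int_0^{s_0}w\,ds$ satisfies $|\Delta W|\le Cm$, and $m(\delta R)^2\le C\delta^2$. Therefore
\[
s_0e^{2C_1}\delta^2\ge s_0w(0,s_0)\ge W(0)\ge\fint_{B_{\delta R}}W-C\delta^2\ge s_0\fint_{B_{\delta R}}w_0-C\delta^2 .
\]
The last average is at least $\frac12\fint_{B_{\delta R}}v_0(\cdot,t_1)_+-2\delta^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{window}
The parameter $\delta$ can be fixed so that, if $v_0(0,0)\le\delta^2$, then
\[
\int_{\tau_0}^{\tau_0+1}\B\,d\tau\le\frac{c_1}6\int_I(\D+\G)\,d\tau .
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails. Since $\B\le C\eps$ by \eqref{A}, we have $D\le C_2\eps$ for a fixed $C_2$. By Lemma~\ref{negative}, $V_-\le CR^2$ in $B_1$ during $[\tau_0,\tau_0+1]$, so the second part of $\B$ vanishes. By Lemma~\ref{harnack}, the first part has integral at most $C\delta^2\eps$. Consequently $\int_I\G\le C\delta^2\eps$.

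If $\xi\le1/2$ and $V>0$, then $d=1/4$ on the levels between $g^{3/4}(y)$ and $0$. Hence $\G\ge cm|\{V>0\}\cap B_{R/2}|$, and
\[
\int_{-e^2}^{-1/e}|\{v_0(\cdot,t)>0\}\cap B_{R/4}|\,dt\le C\delta^2R^n .
\]
Apply \eqref{kato} with a cutoff in $B_{R/4}$, starting from a time in $[-e^2,-e]$ at which this measure is at most $C\delta^2R^n$. We get
\[
|\{v_0(\cdot,t)>\delta^3\}\cap B_{R/5}|\le C\delta^2R^n\qquad\text{for all }t\in[-e,-1/e].
\]
Lemma~\ref{thin}(2) gives $v_0\le C(\delta^3+R^2+\exp(-c\,\delta^{-2/n}))$ in $B_{R/10}\times[-1,-1/e]$. None of these constants depends on $\delta$. For small $\delta$ the first part of $\B$ thus vanishes as well, which is a contradiction.
\end{proof}

\section{The optimal H\"older exponent}\label{sec:main}

All parameters are now fixed, and we take $m$ large. We first show that $\F_1$ stays small until the scale at which $v(0,0)$ becomes visible.

\begin{lemma}\label{barrier}
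Let $v$ satisfy \eqref{small}. Then $\F_1[\pm V]<\eta$ for all $\tau\ge0$ such that $e^{\gamma\tau}|v(0,0)|\le\delta^2$.
\end{lemma}

\begin{proof}
At $\tau=0$ the graphs of $\pm V$ lie below $\Sigma_1$ for $\xi\ge2L$, so $\F_1[\pm V]\le-c$. Suppose that the claim first fails at $\tau_2$, say with $\F_1[V]=\eta$. Let $\tau_1<\tau_2$ be the last time at which $\F_1=-\eta$. By Lemmas~\ref{apriori} and \ref{coarse}, $\F_1'\le-\D+C_\delta\eps$ on $[\tau_1,\tau_2]$. Since $\eps=o(\eta)$, we have $\tau_2>\tau_1+3$ and $\F_1(\tau_1+2)<-3\eta/4$. By Lemma~\ref{negative}, $V\ge-m^{-1/(5n)}$ in $B_1$ during $[\tau_1+2,\tau_2]$.

There is a time $\tau_3\in[\tau_1+2,\tau_2]$ at which $\F_1\le-\eta/2$, $\F_1'\ge0$ and Lemma~\ref{coarse} applies. Then $\D\le C_\delta\eps$ and $|Z|\le C_\delta R^n$ at this time. By Lemma~\ref{F2}, $\F(\tau_3)\le-\eta/4$ and $\F(\tau_2)>\eta/2$. Let $\tau_4$ be the first time after $\tau_3$ with $\F=\eta/2$. On $[\tau_3,\tau_4]$ we have $-m^{-1/2}\le\F_2\le3\eta/2$, so Theorem~\ref{fine} applies. With $W(\tau)=\exp(-\int_{\tau_3}^\tau\F)$ it reads
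\[
(W\F)'\le W\big(\B-c_1(\D+\G)\big).
\]

The weight $W$ varies by a factor of at most $2$ on intervals of length $3$. Divide $[\tau_3,\tau_4]$ into unit intervals, starting from the right, and use Lemma~\ref{window} on those whose window $I$ lies in $[\tau_3,\tau_4]$. Almost every time belongs to at most three windows, so these intervals contribute at most $c_1\int W(\D+\G)$ to $\int W\B$. What remains is an initial interval of length at most $3$, on which $\B\le C\eps$. Hence
\[
0<W(\tau_4)\F(\tau_4)\le-\eta/4+C\eps<0,
\]
a contradiction.
\end{proof}

Let $\alpha=\sigma/m$, with $\sigma$ from Theorem~\ref{profile}. Then $\beta=1/(2-(m-1)\alpha)$ and $\gamma/m=\alpha\beta$.

\begin{theorem}\label{main}
For every $n\ge3$ there is $m_0(n)$ such that the following holds for $m\ge m_0(n)$.
\begin{enumerate}
\item If $u$ is a weak solution of \eqref{pme} in $B_2\times(-2,0]$ with $|u|\le1$, then
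\[
|u(x,t)-u(x',t')|\le C(n,m)\big(|x-x'|^\alpha+|t-t'|^{\alpha\beta}\big)
\]
for all $(x,t)$ and $(x',t')$ in $B_1\times(-1,0]$.
\item There is a weak solution $u_*$ in $\R^n\times(-\infty,0]$ with
\[
u_*(x,0)=c'|x|^\alpha,\qquad u_*(0,t)=-c''|t|^{\alpha\beta},\qquad c',c''>0 .
\]
\end{enumerate}
In particular, $\alpha$ and $\alpha\beta$ are the optimal H\"older exponents in space and in time, and both are attained.
\end{theorem}

\begin{proof}
For (2), take the solution of \eqref{pme} corresponding to $v=|t|^\gamma g(|x|/|t|^\beta)$. It extends continuously to $t=0$, because $r^{-\sigma}g$ has a positive limit.

For (1), place the later of the two points at the origin. By scaling we may assume \eqref{small}. Let $Q_r=B_r\times(-r^{1/\beta},0]$, and define $\varrho\in[0,1]$ by $|v(0,0)|=\delta^2\varrho^\sigma$. Lemmas~\ref{barrier} and \ref{apriori} give
\[
\sup_{Q_r}|v|\le Cr^\sigma\qquad\text{for }\varrho\le r\le1,\ r>0 .
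\]
If $\varrho>0$, the solution $\varrho^{-\sigma}v(\varrho x,\varrho^{1/\beta}t)$ is bounded by $C$ in $Q_1$ and has modulus $\delta^2$ at the origin. By the known modulus of continuity, it stays away from zero in a smaller cylinder depending only on $n$ and $m$. The equation is uniformly parabolic there, so this solution has a Lipschitz bound near the origin. Hence the oscillation of $v$ in $Q_r$ is at most $C(n,m)\varrho^\sigma r/\varrho$ for $r\le\varrho$. In all cases,
\[
|v(x,t)-v(0,0)|\le C(n,m)(|x|^\sigma+|t|^\gamma)\quad\text{in }Q_1 .
\]
The map $s\mapsto|s|^{1/m}\sgn s$ is H\"older continuous with exponent $1/m$, and (1) follows.
\end{proof}

The theorem shows in particular that $\sigma$ does not depend on the choice made in the shooting argument. Because the estimate holds at the endpoint, it also gives the exact growth threshold for ancient solutions.

\begin{theorem}
Let $n\ge3$ and $m\ge m_0(n)$, and let $u$ be a weak solution of \eqref{pme} in $\R^n\times(-\infty,0]$. If $u=o(|x|^\alpha+|t|^{\alpha\beta})$ as $|x|+|t|\to\infty$, then $u$ is constant. The conclusion fails if $o$ is replaced by $O$.
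\end{theorem}

\begin{proof}
Fix $A>0$. For large $r$, the solution $Ar^{-\alpha}u(rx,A^{m-1}r^{1/\beta}t)$ is bounded by $1$ in $B_2\times(-2,0]$. Applying Theorem~\ref{main} and letting $r\to\infty$ gives $A|u(x,t)-u(x',t)|\le C|x-x'|^\alpha$ everywhere. Since $A$ is arbitrary, $u$ does not depend on $x$, and hence it is constant by the equation. The solution $u_*$ proves the last statement.
\end{proof}

\end{document}
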